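\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}

\begin{document}
\title{Ricci solitons with arbitrary topology at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite complex occurs as the homotopy type of the link of an asymptotically conical shrinking gradient Ricci soliton, through any given range of degrees and up to factors of $\C P^\infty$. In particular, every finitely presented group is the fundamental group at infinity of a simply connected shrinking soliton.

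The same cone is shown to be the asymptotic cone of an expanding soliton which itself has the prescribed homotopy type. Hence a Ricci flow passing through a single conical singularity can turn a simply connected manifold into one with an arbitrary finitely presented fundamental group.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{MW}, Munteanu and Wang used the weighted Laplacian to study gradient Ricci solitons at infinity. They proved that an expanding soliton with scalar curvature $S\ge-\frac{n-1}2$ has one end unless it splits, and that a noncompact shrinking soliton has at least linear volume growth. The corresponding connectedness theorem for steady solitons had been obtained in \cite{MW0}. Behind these results lies the question of how far the soliton equation restricts the topology at infinity. The purpose of this paper is to show that, in high dimensions, the fundamental group at infinity of a shrinking soliton is not restricted at all, and that the same is nearly true of the whole homotopy type.

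Recall that a complete manifold $(M^n,g)$ with a complete vector field $X$ is a shrinking or expanding Ricci soliton if
\[
\Ric+\tfrac12L_Xg=\tfrac\lambda2\,g
\]
with $\lambda=1$ or $\lambda=-1$, respectively. It is gradient if $X=\nabla f$. It is asymptotically conical if, outside a compact set, its blow-downs converge in $C^2_{loc}$ to a cone $dr^2+r^2g_\Sigma$ over a closed manifold $\Sigma$, called the link. The components of $\Sigma$ correspond to the ends of $M$, and their fundamental groups are the fundamental groups at infinity.

Much is known in the direction of rigidity. A shrinking gradient soliton has finite fundamental group \cite{Wy}. It has only one end if it is K\"ahler \cite{MW1}, or if $n\geq4$ and $S\le n/3$ \cite{MW3}. Bounds on the number of ends and further criteria for connectedness are given in \cite{MSW,BB,He,OW}. The classical asymptotically conical examples \cite{FIK,DW} are K\"ahler. We are not aware of an earlier conical example whose fundamental group at infinity is infinite.

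A map is called $m$-connected if it induces a bijection on components, isomorphisms on $\pi_j$ for $j<m$, and surjections on $\pi_m$. Here is our first result.

\begin{theorem}\label{A}
Let $K$ be a nonempty finite simplicial complex and $m\ge2$. For every sufficiently large $n$ there is a simply connected, asymptotically conical, shrinking gradient Ricci soliton of dimension $n$ whose link admits an $m$-connected map
\[
\Sigma\longrightarrow K\times(\C P^\infty)^c
\]
for some integer $c\ge 0$.
\end{theorem}

Thus the homology of $K$ in degrees below $m$, torsion included, is a direct summand of that of $\Sigma$. Taking for $K$ a disjoint union of presentation complexes gives the following.

\begin{corollary}
Let $\Gamma_1,\dots,\Gamma_e$ be finitely presented groups. In every sufficiently large dimension there is a simply connected shrinking gradient Ricci soliton with exactly $e$ ends, all conical, whose fundamental groups at infinity are $\Gamma_1,\dots,\Gamma_e$.
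\end{corollary}

For example, the fundamental group at infinity can have unsolvable word problem. Also, the connectedness theorems of \cite{MW0,MW} have no counterpart for general shrinking solitons. Stolarski \cite{St} proved that every complete asymptotically conical shrinking gradient soliton is the blow-up limit of a Type I singularity of a Ricci flow on a closed manifold. So all of these solitons occur as singularity models of closed flows.

Our second result concerns what comes after the singularity.

\begin{theorem}\label{B}
The soliton in Theorem \ref{A} can be chosen so that its cone is also the asymptotic cone of an expanding Ricci soliton $M'$ which admits an $m$-connected map $M'\to K\times(\C P^\infty)^c$.
\end{theorem}

Here $M'$ has one component for each component of $K$. As in \cite{FIK}, the two self-similar solutions form a Ricci flow defined for all real times, which at $t=0$ is a cone with one singular point. For $t<0$ the manifold is simply connected. For $t>0$ its fundamental group can be any finitely presented group. In contrast with dimension three, passing through a singularity can therefore make the topology arbitrarily more complicated.

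Let us point out what is not proved. The lower bound on $n$ depends on $K$ and $m$ and is not explicit, so we obtain nothing in dimension four. We do not claim that $M'$ is gradient, and we do not continue the closed flows of \cite{St} past the singular time.

The solitons are torus quotients of intersections of quadrics, and the small parameter is the reciprocal of the dimension. To leading order the soliton equation is a transport equation, which the quadrics solve exactly. At the next order there is a finite dimensional obstruction, a system of cubic equations for Hermitian matrices. This system has many nondegenerate solutions built from Pauli matrices, enough to encode any simplicial complex.

Several ingredients have precedents. Expansions in the inverse dimension are used in general relativity, see \cite{ES} for a link with Ricci flow, and large spheres appear in \cite[\S6]{P}. The manifolds of \cite{FIK} are circle quotients of a single quadric, and our torus actions are modeled on \cite{WZ}. The richness of the topology of intersections of quadrics was shown in \cite{BM}, and encoding a space by elementary quadratic relations is the idea behind Mn\"ev's theorem \cite{Mn}. An analogue of the corollary for links of complex singularities is due to Kapovich and Koll\'ar \cite{KK}. Estimating conical solitons through the associated flow is a familiar device, see \cite{De,St}.

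The paper is organized as follows. In Section \ref{quadrics} we describe the manifolds and state an existence theorem. It is proved in Section \ref{existence}, using the approximate solutions of Section \ref{approx} and the estimates for the weighted Laplacian in Section \ref{linear}. In Section \ref{pauli} we solve the matrix equations. Theorems \ref{A} and \ref{B} are proved in Section \ref{topology}.

\section{Intersections of quadrics}\label{quadrics}

In this section we reduce the existence of solitons to an algebraic condition and derive the curvature formulas needed later.

Write $\C^k$ as a sum of $b$ blocks, each of dimension one or two. The torus $T_0=U(1)^b$ acts by scalars on the blocks. Let $\cH$ be the space of block diagonal Hermitian matrices. We identify $B\in\cH$ with $B(x)=\langle Bx,x\rangle$, so $\cH$ is the space of $T_0$-invariant quadratic forms. Fix $q_1,\dots,q_r\in\cH$, each an integer multiple of the identity on every block.

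Throughout, $1\le i\le r$ and $1\le j,l\le2r$. Let $y_j\in\C^{N_j}$. The $i$-th circle of $T=U(1)^r$ acts with weight one on $y_i$ and $y_{r+i}$, and with weights $q_i$ on $x\in\C^k$. For $d_j>0$, $B_j\in\cH$ and $\lambda\in\{1,0,-1\}$, put
\[
Z_\lambda=\{(x,y):|y_j|^2=d_j(\lambda+B_j(x))\ \text{for all }j\},\qquad M_\lambda=Z_\lambda/T,
\]
and $\Sigma=M_0\cap\{|x|=1\}$.

For $j\in\{i,r+i\}$ let $j^*$ be the other index of the pair, and set $q_j=q_i$ and $\mu_j=(d_j+d_{j^*})^{-1}$. Write $\{\,,\}$ for the anticommutator. For $\Omega\in\sqrt{-1}\,\cH$ define
\begin{align}
\mathcal L(P)&=\tfrac14\sum_ld_l\{B_l,\{B_l,P\}\}-\sum_i\mu_iq_i^2P,\notag\\
\Psi_j(B,\Omega)&=B_j^2-\mu_j^2q_j^2+\mathcal L(B_j)+\mu_j^2d_{j^*}(B_j-B_{j^*})+[B_j,\Omega].\label{Psi}
\end{align}
We call $(q,d,B)$ \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] The cone $\mathcal P=\{x:B_i(x)\ge0\text{ for all }i\}$ is not $\{0\}$. Each $B_{r+i}$ is positive definite, and $B_{r+i}(x)>B_i(x)$ on $\mathcal P\setminus\{0\}$.
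\item[(A2)] Let $\lambda\in\{1,0,-1\}$ and $x\neq0$, with $\lambda+B_i(x)\ge0$ for all $i$. Then the differentials $dB_i(x)$ of those $i$ for which equality holds are linearly independent.
\item[(A3)] $\Psi(B,\Omega)=0$ for some $\Omega$, and the differential of $\Psi$ in $(B,\Omega)$ is onto at this point.
\end{enumerate}
By (A2), $Z_{\pm1}$ and $Z_0\setminus\{0\}$ are smooth. By (A1), no $y_{r+i}$ vanishes on them, so $T$ acts freely. The dimension of $M_{\pm1}$ is $n=2k+2\sum N_j-3r$. The case $\lambda=0$ of (A2) is transversality at infinity. Hence (A1) and (A2) together are open conditions on $B$, and the diffeomorphism types are locally constant. These two conditions are also unchanged when $B$ is multiplied by a positive number.

\begin{theorem}\label{E}
Let $(q,d,B)$ be admissible. Suppose $\eta>0$ is sufficiently small and the numbers $4\eta(N_j-1)$ are sufficiently close to $d_j$. Then $M_1$ carries a shrinking gradient Ricci soliton and $M_{-1}$ carries an expanding Ricci soliton. They are asymptotic to the same cone, whose link is homotopy equivalent to $\Sigma$.
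\end{theorem}

Until the end of Section \ref{existence}, $\lambda=\pm1$ and the parameters $(d,B,\Omega)$ range over a small compact neighborhood of the given values. We may thus assume
\[
d_j=2\eta p_j,\qquad p_j=2N_j-2.
\]
In particular $n$ is comparable to $\eta^{-1}$. All estimates are uniform in the parameters. ``Invariant'' refers to the group $T_0\times\prod U(N_j)$. We want to solve
\begin{equation}\label{S}
\cS(g,V):=\eta\Ric+\tfrac\lambda2(L_Vg-g)=0,
\end{equation}
which says that $(g/\eta,\lambda V)$ is a soliton.

Put $\rho=(1+|x|^2)^{1/2}$, $Y_0=\frac12x\cdot\partial_x$ and $u_j^0=d_j(\lambda+B_j)$. Let $\mathcal U$ be the set where $\lambda+B_i(x)+\delta\rho^2>0$ for all $i$, with the given value of $B$ and a small fixed $\delta>0$. If $\lambda=1$, then $\mathcal U$ is star shaped. If $\lambda=-1$, it stays away from $0$ and is preserved by $x\mapsto sx$ for $s\ge1$.

Let $S^p$ be the space of smooth functions on $\mathcal U$ whose derivatives of order $s$ are $O(\rho^{p-s})$. We call $v\in S^p$ \emph{conical} if $(2Y_0-p)v\in S^{p-2}$. At infinity such a function is the sum of a homogeneous \emph{leading term} and an element of $S^{p-2}$.

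Let $\theta_j=\operatorname{Im}\langle dy_j,y_j\rangle$. The forms $\vartheta_i=\theta_{r+i}/|y_{r+i}|^2$ define a connection for the action of $T$. Let $Dx$ and $Dy_j$ be the covariant differentials, and put $\Theta_i=\theta_i-|y_i|^2\vartheta_i$ and $\tau_j=|Dy_j|^2$. A \emph{tensor in $S^p$} is an invariant quadratic expression in $Dx$ and the $\rho^{-1}\Theta_i$ with coefficients in $S^p$.

We consider invariant triples $(u,h,Y)$ close to $(u^0,0,Y_0)$. Here the functions $u_j\in S^2$ and the tensor $h\in S^0$ are conical, and $Y-Y_0$ is a vector field on $\mathcal U$ supported near $0$. Define
\[
F_j=|y_j|^2-u_j(x),\qquad Z=\{F_j=0\text{ for all }j\},\qquad \hat g=|dx|^2+\sum|dy_j|^2+h.
\]
Then $M=Z/T$ is diffeomorphic to $M_\lambda$, and $\hat g$ induces a complete metric $g$ on it. Let $V$ be the vector field on $M$ induced by the $\hat g$-orthogonal projection to $TZ$ of $Y+\frac12\sum y_j\cdot\partial_{y_j}$. We write $G_{jl}=\hat g(dF_j,dF_l)$, with inverse $G^{jl}$.

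Let $(X,\gamma)\subset M$ be the totally geodesic submanifold on which each $y_j=\sqrt{u_j}\,e^{\sqrt{-1}\varphi_j}$ is nonzero and lies in the first coordinate line. Setting $\varphi_{r+i}=0$ gives coordinates $(x,\varphi_i)$ on $X$. Along $X$ we have $TM=TX\oplus\bigoplus\cW_j$, where $\cW_j=y_j^\perp$ is a complex subspace of real dimension $p_j$, with complex structure $J$. Put
\[
\bn_j=\tfrac12\nabla\log u_j,\qquad\bm_j=u_j^{-1}\partial_{\varphi_j}.
\]
The orbit of $X$ is a warped bundle over $\prod\C P^{N_j-1}$ with fiber $X$. For $v\in TX$ and orthonormal $e,e'\in\cW_j$, the Koszul and O'Neill formulas give
\begin{equation}\label{curv}
\begin{aligned}
\nabla_ev&=\langle\bn_j,v\rangle e+\langle\bm_j,v\rangle Je,\\
R(v,e,e,v)&=-\langle\nabla_v\bn_j,v\rangle-\langle\bn_j,v\rangle^2+\langle\bm_j,v\rangle^2,\\
R(e',e,e,e')&=u_j^{-1}-|\bn_j|^2+3\langle Je,e'\rangle^2(u_j^{-1}-|\bm_j|^2).
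\end{aligned}
\end{equation}
The sectional curvature between $\cW_j$ and $\cW_l$ is $-\langle\bn_j,\bn_l\rangle$ for $j\ne l$. By invariance, $\cS$ is block diagonal and equals $A_jg$ on $\cW_j$ for some function $A_j$. Setting $U=V-\frac\lambda2\sum d_j\bn_j$ and summing, we find
\begin{align}
\cS|_{TX}&=\tfrac\lambda2(L_U\gamma-\gamma)+\tfrac12\sum d_j(\bm_j\otimes\bm_j-\bn_j\otimes\bn_j)+\eta\Ric_\gamma,\label{SX}\\
2u_jA_j&=\lambda(Uu_j-u_j)+d_j-\eta\Big(\Delta_\gamma u_j-\frac{|\nabla u_j|^2}{u_j}-4(1-u_j|\bm_j|^2)\Big).\label{SA}
\end{align}
The tensor $h$ annihilates $y_j\cdot\partial_{y_j}$, so this vector projects to $u_j\bn_j$. Therefore
\begin{equation}\label{U}
U=Y-\tfrac12\sum e_j\bn_j,\qquad e_j:=Yu_j-u_j+\lambda d_j.
\end{equation}
These formulas look singular where $u_i=0$. The next lemma shows that they are not.

\begin{lemma}\label{regular}
We have $\cS(g,V)=\sum A_j\tau_j+H$, where
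\[
(A,H)=\cS^0(u,h,Y)+\eta\,\cS^1(u,h).
\]
The differential expressions $\cS^0$ and $\cS^1$ depend on $d$ but not on $\eta$. They are defined on all of $\mathcal U$ and are smooth maps with values in $S^{-2}$. The first component of $\cS^0$ is
\begin{equation}\label{A0}
A_j^0=2\lambda\sum_lG^{jl}e_l.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{regular}]
By the Gauss and O'Neill equations, the pull-back of $\cS$ to $Z$ is the restriction of an invariant tensor which is rational in $x$, $y$ and the jets of $(u,h,Y)$ at $x$. Apart from powers of $\rho$, the denominators are products of the $|y_{r+i}|^2$, $\det\hat g$, $\det G$ and the Gram determinant of the generators of $T$.

By the first fundamental theorem for the unitary group, the numerators and denominators are polynomial in $|y_j|^2$, $d|y_j|^2$, $\theta_j$ and $|dy_j|^2$. Substitute $u_j$ for $|y_j|^2$ and $du_j$ for $d|y_j|^2$, and restrict to $\vartheta=0$. This gives the stated form. By (A1) and (A2), the denominators, normalized by powers of $\rho$, are bounded away from zero where all $u_i\ge0$. By compactness they remain so on $\mathcal U$ if $\delta$ is small.

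Where $u>0$, the computation leading to \eqref{SX} and \eqref{SA} shows that $\Ric$ is affine in the $p_j$. Identities between rational expressions extend from an open set, so this holds everywhere, with regular coefficients. Since $\eta p_j=d_j/2$, we obtain $\cS^0$ and $\cS^1$.

The Ricci terms lie in $S^{-2}$ by homogeneity. Let $E=Y_0+\frac12\sum y_j\cdot\partial_{y_j}$. Where $Y=Y_0$ we have, on horizontal vectors,
\begin{equation}\label{LV}
L_Vg-g=L_Eh-h-2\sum(u_j-Y_0u_j)\,G^{jl}\Hess F_l.
\end{equation}
This lies in $S^{-2}$ because $u$ and $h$ are conical. Finally, projecting to the normal space of $Z$ gives $\delta_{jl}u_j^{-1}-\langle\bn_j,\bn_l\rangle=4G^{jl}$. Together with \eqref{SA} and \eqref{U}, this proves \eqref{A0}.
\end{proof}

Below, $|\cdot|$ denotes the Hilbert--Schmidt norm.

\begin{lemma}\label{reduction}
Uniformly in the $N_j$, the values on unit vectors of $\nabla^s\Rm$ and $\nabla^s(L_Vg-g)$ are $O(\rho^{-2-s})$. The same is true of $\nabla^s(\sum A_j\tau_j+H)$ for $(A,H)$ bounded in $S^{-2}$. The values of $\Hess|x|^2$ are $O(1)$. Moreover,
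\begin{equation}\label{Rm}
\eta|\Rm|\le C\rho^{-2}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{reduction}]
A point and $s$ tangent vectors at it can be moved by $\prod U(N_j)$ into the submanifold on which each $y_j\in\C^{s+1}$. This submanifold is totally geodesic, is tangent to $V$, and has fixed dimension. On it the bounds follow from homogeneity and \eqref{LV}.

For \eqref{Rm}, choose unitary bases of the $\cW_j$ at a point of $X$. The isotropy group rotates each basis line separately. Hence a component of $\Rm$ vanishes unless every such line which occurs among its four arguments occurs at least twice. Only $O(n^2)$ components remain.
\end{proof}

\section{Approximate solitons}\label{approx}

We now solve \eqref{S} to arbitrary order in $\eta$, up to a finite dimensional obstruction. Fix a radial cut-off function $\chi(x)$, equal to one near $0$ and with small support. For $\beta\in\cH^{2r}$ put
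\[
\cO(\beta)=\chi\sum\beta_j(x)\tau_j.
\]

\begin{proposition}\label{formal}
Let $\nu\ge2$. For $\lambda=\pm1$ there is a triple $(u,h,Y)$, polynomial in $\eta$, smooth in $(d,B,\Omega)$, and equal to $(u^0,0,Y_0)$ at $\eta=0$, such that
\[
\cS(g,V)=\eta\,\cO(\beta)+\mathcal R\quad(\lambda=1),\qquad\cS(g,V)=\mathcal R\quad(\lambda=-1).
\]
Here $\beta=2\Psi(B,\Omega)+O(\eta)$, and the coefficients of $\eta^{-\nu}\mathcal R$ are bounded in $S^{-2}$. The two triples have the same leading terms at infinity.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{formal}]
\emph{The model.} For $(u^0,0,Y_0)$ we have $e=0$, so $A^0=0$ and $U=Y_0$. Write $a_j=\sqrt{u_j}$. Then $\gamma$ is the quotient by $T$ of
\[
\hat\gamma=|dx|^2+\sum(da_j^2+a_j^2d\varphi_j^2).
\]
Since $Y_0a_j=\frac12(a_j-\lambda d_j/a_j)$, we get
\[
L_{Y_0}\hat\gamma-\hat\gamma=\lambda\sum d_j(a_j^{-2}da_j^2-d\varphi_j^2).
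\]
On horizontal vectors $d\varphi_j=\langle\bm_j,\cdot\rangle$. Thus \eqref{SX} gives $\cS^0(u^0,0,Y_0)=0$.

\emph{The linearization.} Denote variations at the model by dots. By \eqref{A0},
\begin{equation}\label{dotA}
\dot A=2\lambda G^{-1}\dot e,\qquad\dot e_j=(Y_0-1)\dot u_j+\dot Yu_j^0.
\end{equation}
If only $h$ varies, then $U=Y_0$, and \eqref{SX} shows that
\begin{equation}\label{dotH}
\dot H=\tfrac\lambda2(Y_0+\mathcal N)\dot h,
\end{equation}
where $Y_0$ acts on the coefficients and $\mathcal N$ is a matrix. By Lemma \ref{regular} and \eqref{LV}, $\mathcal N$ is smooth on $\mathcal U$ and lies in $S^{-2}$.

Let $\lambda=1$. At $x=0$ the vectors $a_j^{-1}\partial_{\varphi_j}$ are the projections of an orthonormal basis. Hence
\begin{equation}\label{Pi}
\sum d_j\,\bm_j\otimes\bm_j=\Pi\quad\text{at }x=0,
\end{equation}
where $\Pi$ is the orthogonal projection to the $\varphi$ directions. So $\mathcal N(0)$ acts on the $xx$, $x\varphi$ and $\varphi\varphi$ components by $0$, $\frac12$ and $1$, respectively.

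\emph{The recursion for $\lambda=1$.} At each order in $\eta$ we must solve
\[
\dot A_j=f_j+\chi\dot\beta_j,\qquad\dot H=f,
\]
where $f_j,f\in S^{-2}$ are determined by the lower orders. We take $\dot Y=\chi\,\mathsf cx$ with $\mathsf c\in\cH$. At the first order we add to it the fixed field $4\chi\,\Omega x$.

The values $\dot e_j(0)$ are determined by the $f_j(0)$. By \eqref{SX} and \eqref{U}, the $xx$ component of $\dot H(0)$ is
\[
\mathsf c-\tfrac12\sum\dot e_j(0)\nabla\bn_j(0).
\]
We choose $\mathsf c$ so that this is the $xx$ component of $f(0)$.

Next, \eqref{dotA} becomes $(Y_0-1)\dot u_j=v_j$ with $v_j\in S^0$ invariant, hence even. Since $G(0)$ is invertible, there is a unique $\dot\beta$ for which the quadratic Taylor terms of all the $v_j$ vanish. Then
\[
\dot u_j(x)=-v_j(0)+2\int_0^1s^{-3}\big(v_j(sx)-v_j(0)\big)\,ds
\]
is a smooth conical solution in $S^2$.

It remains to solve $(Y_0+\mathcal N)\dot h=v$, where $v\in S^{-2}$ and the $xx$ component of $v(0)$ is zero. After subtracting a constant from $\dot h$, we may assume $v(0)=0$. Then
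\[
\dot h(x)=2\int_0^1\Phi(s,x)\,v(sx)\,\frac{ds}s,
\]
where $\Phi$ is the propagator of $Y_0+\mathcal N$ from $sx$ to $x$. As $s\to0$, $\Phi$ and its $x$-derivatives stay bounded, because $\mathcal N(0)$ is diagonal and nonnegative. So $\dot h$ is smooth. It is conical in $S^0$ because $\mathcal N$ and $v$ lie in $S^{-2}$.

\emph{The recursion for $\lambda=-1$.} Keep $Y=Y_0$. At each order, subtract from $\dot u$ and $\dot h$ the leading terms found for $\lambda=1$. Solve \eqref{dotA} and then \eqref{dotH} by the same integrals, with $-\int_1^\infty$ in place of $\int_0^1$ and without the terms $v_j(0)$. The integrals converge and give solutions in $S^0$ and $S^{-2}$. There is no obstruction.

In both cases the bound on $\mathcal R$ follows from Taylor's formula and Lemma \ref{regular}.

\emph{The first obstruction.} Let $\lambda=1$ and write $U=Y_0+\eta U^1+O(\eta^2)$. From now on $\gamma$ and $u$ refer to the model. Consider the $xx$ component of \eqref{SX} at $x=0$, to order $\eta$. It says that the symmetric part of the linear term of $U^1$ is $-\Ric_\gamma(0)$. By \eqref{U}, the skew part is $4\Omega$.

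The operator $Y_0-1$ produces no quadratic terms. So \eqref{SA} shows that $2d_j\beta_j|_{\eta=0}$ is the quadratic Taylor term of
\begin{equation}\label{obs}
-\big(\Delta_\gamma u_j+\Ric_\gamma(0)(x,\nabla u_j)\big)+4\langle\Omega x,\nabla u_j\rangle+\frac{|\nabla u_j|^2}{u_j}+4(1-u_j|\bm_j|^2).
\end{equation}
The two middle terms contribute $4d_j[B_j,\Omega]$ and $4d_jB_j^2$.

For the last term, let $j\in\{i,r+i\}$. Then $1-u_j|\bm_j|^2=u_j(\mathcal G^{-1})_{ii}$, where $\mathcal G$ is the Gram matrix of the generators of $T$. Up to order four this equals $u_j/(u_j+u_{j^*}+|q_jx|^2)$. Its quadratic term is
\[
d_j\mu_j^2\big(d_{j^*}(B_j-B_{j^*})-q_j^2\big).
\]

For the first term we claim that, for $P\in\cH$, the quadratic term of $\Delta_\gamma P+\Ric_\gamma(0)(x,\nabla P)$ is $-4\mathcal L(P)$. We build $\gamma$ in three steps.

First take the graph metric $|dx|^2+\sum da_l^2$, and let $S_l=\Hess a_l(0)=\sqrt{d_l}\,B_l$. The quadratic term of $\Delta P$ is
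\[
-2\sum\big(\langle PS_lx,S_lx\rangle+\operatorname{tr}S_l\,\langle S_lx,Px\rangle\big),
\]
and $\Ric(0)=\sum((\operatorname{tr}S_l)S_l-S_l^2)$, with real traces. The traces cancel in the sum, which is $-\sum d_l\{B_l,\{B_l,P\}\}$.

Next add the circles $a_l^2d\varphi_l^2$. With $\psi=\sum\log a_l$, this adds $\langle\nabla\psi,\nabla P\rangle$ to $\Delta P$ and $-\Hess\psi$ to $\Ric(0)$. The two contributions cancel.

Finally divide by $T$, and let $\psi$ now be the logarithm of the volume of the orbits. This adds $-\langle\nabla\psi,\nabla P\rangle$ to $\Delta P$. By O'Neill's formula it adds $\Hess\psi+2\sum\mu_iq_i^2$ to the $xx$ component of $\Ric(0)$. The net contribution is $4\sum\mu_iq_i^2P$, and the claim follows.

Hence the quadratic term of \eqref{obs} is $4d_j\Psi_j$, and $\beta|_{\eta=0}=2\Psi$.
\end{proof}

\section{Analysis of the weighted Laplacian}\label{linear}

Let $(M,g,V)$ be given by Proposition \ref{formal}. In this section we invert the linearized operator
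\[
\cD w=\eta\Delta_Lw-\lambda(L_Vw-w)
\]
on invariant symmetric $2$-tensors, where $\Delta_L$ is the Lichnerowicz Laplacian. The loss is a fixed power of $\eta^{-1}$. Exponents denoted by $C$ do not depend on $\nu$, although the required smallness of $\eta$ does.

By the definition of $\cS$,
\begin{equation}\label{D}
\cD w=\eta\Delta w-\lambda\nabla_Vw+2\eta\Rm*w-\{\cS,w\}+(\text{skew term}).
\end{equation}
The last term is the action of the skew part of $\nabla V$, and is pointwise orthogonal to $w$. The eigenvalues of $\cS$ are $O(\eta\rho^{-2})$. So by \eqref{Rm} and Kato's inequality there is a constant $C_0$, independent of $\eta$ and $\nu$, such that where $w\ne0$
\begin{equation}\label{kato}
\mathcal B|w|\ge-|\cD w|,\qquad\mathcal B:=\eta\Delta-\lambda V+C_0\rho^{-2}.
\end{equation}

Put $z=|x|^2$. On invariant functions, $\eta\Delta-\lambda V=\eta\Delta_\gamma-\lambda U$. By Lemma \ref{reduction}, both $\Delta_\gamma z$ and $\langle\bn_j,\nabla z\rangle$ are bounded, the latter being the value of $\Hess z$ on a unit vector of $\cW_j$. Since $e_j=O(\eta)$, \eqref{U} gives
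\begin{equation}\label{z}
(\eta\Delta-\lambda V)z=-\lambda z+O(\eta),\qquad|\nabla z|^2\le Cz,\qquad Vz=z+O(1).
\end{equation}

Let $[\,\cdot\,]$ be the H\"older seminorm of exponent $\frac12$, taken along geodesics whose length is at most a small fixed multiple of $\rho$. Set
\[
\|F\|_0=\sup\big(\rho^2|F|+\rho^{5/2}[F]\big),\qquad\|w\|_2=\sup\big(|w|+\rho|\nabla w|\big)+\|\nabla^2w\|_0.
\]

\begin{lemma}\label{schauder}
Suppose $w$ is bounded, and $w=O(\rho^{-2})$ if $\lambda=-1$. Then
\[
\|w\|_2\le\eta^{-C}\big(\|\cD w\|_0+\sup|w|\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{schauder}]
We first record that the interior Schauder estimate for a heat system on $\mathbb R^n$, with H\"older norms in space only (see \cite{Br}), has constants polynomial in $n$. The directional derivatives of the heat kernel $H_t$ satisfy
\[
\int|\partial^sH_t(y)|\,|y|^{1/2}dy\le Cn\,t^{1/4-s/2},\qquad s=2,3.
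\]
For compactly supported $v$, Duhamel's formula therefore gives
\[
\sup_t\,[\partial^2v]\le n^C\sup_t\,[(\partial_t-\Delta)v].
\]
One passes to variable coefficients by cutting off, freezing the coefficients and interpolating. Suppose the coefficients are bounded in $C^1$ by a power of $n$. Then this can be done on balls whose radius is an inverse power of $n$, and each step costs only a power of $n$.

Now fix a point of $M$ at which $\rho=\rho_0$. Let $\phi_t$ be the flow of $V$ for time $-\log(1+\lambda t)$, and put
\[
g_t=(1+\lambda t)\phi_t^*g,\qquad w_t=(1+\lambda t)\phi_t^*w.
\]
Then
\[
(\partial_t+\eta\Delta_{L,g_t})w_t=\phi_t^*\cD w,\qquad\partial_tg_t=\lambda\phi_t^*(g-L_Vg).
\]
The first equation is a heat equation in the variable $-t$. By \eqref{z},
\[
(1+\lambda t)\,\rho^2\circ\phi_t=\rho^2+O(t).
\]
This is comparable to $\rho_0^2$ near the chosen point, for $0\le t\le c\rho_0^2$.

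If $\lambda=-1$, these objects are defined only for $t<1$. When $c\rho_0^2\geq1$, we have $w_t\to0$ uniformly as $t\to1$, and $g_t$ converges. We then extend $w_t$ and the right hand side by zero, and $g_t$ by its limit.

Rescale lengths by $\rho_0^{-1}$ and pull back by the exponential map. Lemma \ref{reduction} shows that the equation has polynomially bounded coefficients, close to the Euclidean ones, on a parabolic cylinder of size $\eta^C$. The right hand side is controlled by $\|\cD w\|_0$. The interior estimate at $t=0$ proves the lemma.
\end{proof}

For $\lambda=1$ we need the limit of $\cD$ near $x=0$. Along $X$, an invariant tensor has the form
\[
w=w_X+\sum p_j^{-1/2}w_j\,g|_{\cW_j},\qquad|w|^2=|w_X|^2+\sum w_j^2.
\]
We regard $(w_X,w_j)$ as a function of $x'=\eta^{-1/2}x$ with values in a fixed vector space, using the coordinates $(x,\varphi_i)$. Let $\Delta'=\Delta_{x'}-\frac12x'\cdot\partial_{x'}$.

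\begin{lemma}\label{limit}
Let $\lambda=1$. As $\eta\to0$, the coefficients of $\cD$ converge locally uniformly in $x'$ to those of
\[
\cD_\infty(w_X,w_j)=\big(\Delta'w_X-\tfrac12\{\Pi,w_X\},\ \Delta'w_j+w_j\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{limit}]
For bounded $x'$ we have $\bn_j=O(\sqrt\eta)$ and $U=Y_0+O(\eta|x|)$. We use \eqref{D}.

Let $e\in\cW_j$ be a unit vector. Differentiating along the rotation in the direction $e$ and using \eqref{curv}, we get
\[
\nabla^2_{e,e}w=\nabla_{\bn_j}w+[\Gamma_e,[\Gamma_e,w]].
\]
Here $\Gamma_e$ is the skew endomorphism with $\Gamma_ev=\langle\bn_j,v\rangle e+\langle\bm_j,v\rangle Je$ for $v\in TX$, which exchanges $TX$ and $\cW_j$.

Sum over $e$ and $j$ and multiply by $\eta$. The first terms combine with $-\nabla_V$ to give $-\nabla_U$. Together with the derivatives along $X$, this converges to $\Delta'$. The second terms act on $w_X$ by
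\[
-\tfrac12\sum d_j\{\bn_j\otimes\bn_j+\bm_j\otimes\bm_j,\,w_X\},
\]
which tends to $-\frac12\{\Pi,w_X\}$ by \eqref{Pi}. Their other entries are $O(\eta\sqrt{p_j})$ or $O(p_j^{-1/2})$, hence $O(\sqrt\eta)$.

By \eqref{curv}, the entry of $2\eta\Rm*$ from $w_j$ to itself tends to $\lim 2\eta p_j/u_j=1$, and all other entries are $O(\sqrt\eta)$. The term $\{\cS,w\}$ is $O(\eta)$. So is the skew term, because for the model $V$ is the gradient of $\frac14(|x|^2+\sum|y_j|^2)$.
\end{proof}

The operator $\cD_\infty$ is self-adjoint for the Gaussian weight $e^{-|x'|^2/4}$. By the Hermite expansion, its invariant kernel among tensors of polynomial growth is finite dimensional. It consists of the constant $xx$ tensors $\mathsf c\in\cH$, and of the tuples $w_j=\beta_j(x')-\bar\beta_j$, where $\beta\in\cH^{2r}$ and $\bar\beta_j$ is the Gaussian mean of $\beta_j$.

We call $w$ \emph{normalized} if its components are orthogonal to this kernel in $L^2(\{|x'|\le1\})$. Put $\zeta_{\mathsf c}=\chi\,\mathsf cx$, viewed as a vector field on $M$.

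\begin{proposition}\label{inverse}
Let $\eta$ be small and let $F$ be invariant with $\|F\|_0<\infty$.

(a) If $\lambda=1$, there are a unique bounded, invariant, normalized $w$ and unique $\beta\in\cH^{2r}$, $\mathsf c\in\cH$ such that
\begin{equation}\label{aug}
\cD w+\eta^{-1/2}\cO(\beta)+L_{\zeta_{\mathsf c}}g=F.
\end{equation}
They satisfy $\|w\|_2+|\beta|+|\mathsf c|\le\eta^{-C}\|F\|_0$.

(b) If $\lambda=-1$, there is a unique $w=O(\rho^{-2})$ with $\cD w=F$. It is invariant, and $\|w\|_2\le\eta^{-C}\|F\|_0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{inverse}]
(b) Here $z$ is bounded below by a positive constant. By \eqref{z}, the functions $\psi_a=z^{-a}e^{C_0/z}$ satisfy $\mathcal B\psi_a\le-\frac a2\psi_a$ for $a=\frac12$ and $a=1$. Solve Dirichlet problems on an exhaustion. By \eqref{kato} and the maximum principle, this gives a solution with $|w|\le C\psi_1\|F\|_0$. Comparison with small multiples of $\psi_{1/2}$ gives uniqueness, hence invariance. Now apply Lemma \ref{schauder}.

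(a) Let $\kappa=2C_0+2$ and
\[
\psi=\Big(\frac{1+z/\eta}{1+z}\Big)^\kappa,\qquad\theta=\frac{d\log\psi}{dz}=\frac{\kappa(1-\eta)}{(\eta+z)(1+z)}.
\]
Then $1\le\psi\le\eta^{-\kappa}$ and $|\theta'|+\theta^2\le C\theta/(\eta+z)$. By \eqref{z},
\[
(\eta\Delta-V)\psi\le\theta\,(C\eta-z)\,\psi.
\]
So there is a constant $R$, independent of $\eta$, such that
\[
\mathcal B\psi\le-\rho^{-2}\psi\quad\text{and}\quad\mathcal B(\rho^2\psi)<0\qquad\text{on }\{|x'|\ge R\},
\]
while $\mathcal B\psi\le C\psi$ everywhere. Apply the maximum principle, adding a small multiple of $\rho^2\psi$ to the barrier. For bounded $w$ it yields
\begin{equation}\label{barrier}
\sup\frac{|w|}\psi\le\sup_{|x'|\le R}|w|+\sup\frac{\rho^2|\cD w|}\psi.
\end{equation}

We claim that every solution of \eqref{aug} as in the statement satisfies
\begin{equation}\label{apriori}
\sup\frac{|w|}\psi+|\beta|+|\mathsf c|\le C\sup\frac{\rho^2|F|}\psi.
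\end{equation}
Otherwise there is a sequence with $\eta\to0$ and convergent parameters, along which the left side equals one and the supremum on the right tends to zero.

The tensors $\eta^{-1/2}\cO(\beta)$ and $L_{\zeta_{\mathsf c}}g$ are supported where $\chi\neq0$, and are bounded by $C\psi|\beta|$ and $C\psi|\mathsf c|$. After passing to a subsequence, their components converge locally to
\[
\big(0,\ (d_j/2)^{1/2}\beta_j(x')\big)\qquad\text{and}\qquad(2\mathsf c,\,0).
\]
By Lemma \ref{limit} and interior elliptic estimates in the variable $x'$, a further subsequence of $w$ converges locally uniformly. The limit is normalized, has polynomial growth, and satisfies
\[
\cD_\infty w=-\big(2\mathsf c,\ (d_j/2)^{1/2}\beta_j(x')\big).
\]
Pair this equation with the kernel element $(\mathsf c,\beta_j-\bar\beta_j)$. We get $\mathsf c=0$, and each $\beta_j$ has zero variance, so $\beta=0$. Thus $w$ lies in the kernel, and $w=0$ by the normalization. By \eqref{barrier}, the left side of \eqref{apriori} then tends to zero. This contradiction proves the claim.

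For existence, let $\cD'=\cD-\Lambda\chi$, where $\Lambda$ is so large that $\psi$ and $\rho^2\psi$ are strict supersolutions of $\mathcal B-\Lambda\chi$ everywhere. As in (b), $\cD'w=F'$ has a unique bounded solution whenever $\|F'\|_0<\infty$. The map $F'\mapsto\chi(\cD')^{-1}F'$ is compact by local Schauder estimates.

In the unknowns $(F',\beta,\mathsf c)$, equation \eqref{aug} together with the normalization is therefore a Fredholm problem. Its index is zero, because the number of normalizing conditions is $\dim\cH^{2r}+\dim\cH$. It is injective by \eqref{apriori}, hence solvable. The stated bound follows from \eqref{apriori} and Lemma \ref{schauder}.
\end{proof}

\section{Existence of solitons}\label{existence}

We now correct the approximate solutions. Two known results will be used. By Naber \cite[Theorem 1.2]{N}, a complete shrinking soliton with complete vector field and bounded curvature is a gradient shrinking soliton for some potential function. By Munteanu and Wang \cite{MW2}, a shrinking gradient soliton whose Ricci curvature tends to zero at infinity is smoothly asymptotic to a cone.

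\begin{proof}[Proof of Theorem \ref{E}]
Following DeTurck, let
\[
W(w)=-\eta\,(g+w)^{ab}\big(\Gamma(g+w)-\Gamma(g)\big)_{ab}.
\]
Then
\begin{equation}\label{expand}
\cS\big(g+w,\,V+\lambda W(w)-\lambda\zeta_{\mathsf c}\big)=\cS(g,V)-\tfrac12\big(\cD w+L_{\zeta_{\mathsf c}}g\big)+Q(w,\mathsf c),
\end{equation}
where $\mathsf c=0$ if $\lambda=-1$. The remainder $Q$ consists of $-\frac12L_{\zeta_{\mathsf c}}w$ and of terms of the types $w*\nabla^2w$, $\nabla w*\nabla w$ and $\Rm*w*w$, contracted with $g^{-1}$ and $(g+w)^{-1}$. It does not involve $V$.

Suppose $\|w\|_2+|\mathsf c|\le\varepsilon$, where $\varepsilon$ is less than a sufficiently high power of $\eta$. On this ball $Q$ is Lipschitz into $\|\cdot\|_0$, with constant $\eta^{-C}\varepsilon$. By Lemma \ref{reduction}, $\|\mathcal R\|_0\le\eta^{\nu-C}$. We fix $\nu$ large compared with all the exponents $C$.

\emph{The shrinking soliton.} Let $\lambda=1$. By Proposition \ref{inverse} and the contraction principle, the equation
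\[
\cD w+\eta^{-1/2}\cO(\beta')+L_{\zeta_{\mathsf c}}g=2\big(\mathcal R+Q(w,\mathsf c)\big)
\]
has a unique normalized invariant solution with $\|w\|_2+|\beta'|+|\mathsf c|\le\eta^{\nu/2}$. Its size is in fact at most $\eta^{\nu-C}$. For this solution, \eqref{expand} equals $\eta\,\cO(\tilde\beta)$, where
\[
\tilde\beta=\beta+\tfrac12\eta^{-3/2}\beta'=2\Psi(B,\Omega)+O(\eta).
\]

For fixed $\eta$ and $d$, the vector $\tilde\beta$ is continuous in $(B,\Omega)$. Indeed, along a convergent sequence of parameters the manifolds converge smoothly on compact sets. A subsequence of the solutions converges locally to a solution in the same ball, and that solution is unique.

By (A3), there is an affine subspace of parameters on which $\Psi$, with the given value of $d$, is a local diffeomorphism at its zero. Brouwer's theorem gives $(B,\Omega)$ with $\tilde\beta=0$, provided $\eta$ is small and $d$ is close to the given value. We fix these parameters.

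The equation now satisfied by $w$ is elliptic, so $w$ is smooth. The metric $g+w$ is complete and has curvature $O(\rho^{-2})$. The vector field has linear growth, so it is complete. By the two results quoted above, $(g+w)/\eta$ is an asymptotically conical shrinking gradient soliton.

\emph{The cone.} Let $u^\infty,h^\infty$ be the common leading terms in Proposition \ref{formal}. They define a metric $g_{\mathcal C}$ on
\[
\mathcal C=\{x\ne0,\ |y_j|^2=u_j^\infty(x)\}/T\ \cong\ \Sigma\times(0,\infty).
\]
For either value of $\lambda$ we have $V=E+O(\rho^{-1})$, with corresponding bounds on derivatives. Let $\phi_s$ be the flow of $V$. On a region $\{\rho\ge\rho_1\}$ the limit
\[
\Xi_\lambda=\lim_{s\to\infty}e^{-s/2}\phi_s
\]
exists and differs from the inclusion by $O(\rho^{-1})$, again with derivatives. It is an equivariant diffeomorphism onto a neighborhood of infinity in $\mathcal C$. It carries $V$ to $E$, and $g$ to $g_{\mathcal C}+O(\rho^{-2})$. As in Lemma \ref{reduction}, $\rho_1$ and these bounds do not depend on the $N_j$.

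On the shrinking soliton, $L_Vw-w=\eta\Delta_Lw-\cD w=O(\rho^{-2})$. Hence the blow-downs of $(\Xi_1)_*w$ converge uniformly to a tensor $w_\infty$ with $L_Ew_\infty=w_\infty$. The scale invariant $C^{2,1/2}$ norm of $w_\infty$ is at most $\eta^{\nu-C}$, and by interpolation the convergence is in $C^2$. So $(\mathcal C,(g_{\mathcal C}+w_\infty)/\eta)$ is the asymptotic cone of the soliton. In particular its link is homotopy equivalent to $\Sigma$.

\emph{The expanding soliton.} Let $\lambda=-1$. Let $w_1$ be $\Xi_{-1}^*w_\infty$, multiplied by a function of $\rho$ which vanishes for $\rho\le2\rho_1$ and equals one for $\rho\ge3\rho_1$. Since $L_Vw_1=w_1$ for $\rho\ge3\rho_1$, we have
\[
\|w_1\|_2+\|\cD w_1\|_0\le\eta^{\nu-C}.
\]
Proposition \ref{inverse}(b) and the contraction principle give $w_2=O(\rho^{-2})$, with $\|w_2\|_2\le\eta^{\nu-C}$, such that
\[
\cD w_2=-\cD w_1+2\big(\mathcal R+Q(w_1+w_2,0)\big).
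\]
By \eqref{expand} and elliptic regularity, $(g+w_1+w_2)/\eta$ is a smooth complete expanding soliton. By interpolation, the blow-downs of $w_2$ tend to zero in $C^2$. So the asymptotic cone is again $(\mathcal C,(g_{\mathcal C}+w_\infty)/\eta)$. The theorem is proved.
\end{proof}

\section{Solutions of the matrix equations}\label{pauli}

In this section we construct solutions satisfying (A3). Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. We call $P\in\cH$ \emph{elementary} if each of its blocks is a positive multiple of $\pm I$, or of $\pm\sigma_e$ for some $e$. We write $|P|=\sqrt{P^2}$, which is a scalar on each block.

\begin{proposition}\label{solve}
Let $P_1,\dots,P_r$ be elementary and put $t_i=|P_i|$. On each two dimensional block, let $W_e$ be the sum of $t_i^2$ over those $i$ for which $P_i$ is a multiple of $\sigma_e$. Assume that $W_1,W_2,W_3$ are positive and distinct on every such block.

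Let $q_i=Rt_i+O(1)$, $d_i=\varepsilon/R$ and $d_{r+i}=1$. If $\varepsilon>0$ is small and then $R$ is large, there is a $B$ satisfying (A3) with $R^{-1}(B_i,B_{r+i})$ as close to $(P_i,t_i)$ as we wish.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{solve}]
The equations decouple over the blocks, so we consider one block. All the $\mu_j$ equal $\mu=(1+\varepsilon/R)^{-1}$. Put $\tilde t_i=q_i/R$ and substitute
\[
B_i=R\ell_i,\qquad B_{r+i}=\mu q_i+\varpi_i,\qquad\Omega=R\omega,\qquad\mathcal M=\mathcal L/R.
\]
Since $\mu-\mu^2=\mu^2\varepsilon/R$, we have
\[
\mathcal M(P)=\sum_i\Big(\mu\tilde t_i\{\varpi_i,P\}+\tfrac\varepsilon4\{\ell_i,\{\ell_i,P\}\}-\varepsilon\mu^2\tilde t_i^{\,2}P\Big)+O(R^{-1}).
\]
Introduce a new unknown $\Lambda$ through the equation $\mathcal M(I)=\Lambda/R$. Divide $\Psi_i$ by $R^2$ and $\Psi_{r+i}$ by $R$, and in the latter replace $R\mathcal M(I)$ by $\Lambda$. As $R\to\infty$ the resulting system converges smoothly, on bounded sets, to
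\begin{align}
\ell_i^2-t_i^2+\mathcal M(\ell_i)+[\ell_i,\omega]&=0,\label{l1}\\
2t_i\varpi_i+t_i\Lambda+\mathcal M(\varpi_i)+[\varpi_i,\omega]&=0,\label{l2}\\
\mathcal M(I)=2\sum t_i\varpi_i+\varepsilon\sum(\ell_i^2-t_i^2)&=0.\label{l3}
\end{align}
It suffices to find a solution of the limit system, with $\ell$ close to $P$, at which the differential is onto. Such a solution persists for large $R$. Eliminating $\Lambda$ then gives (A3).

In the limit system,
\[
\mathcal M(P)=\tfrac12\{\mathcal M(I),P\}-\tfrac\varepsilon4\sum_i[\ell_i,[\ell_i,P]].
\]
Using \eqref{l3}, we may drop the first term on the right in \eqref{l1} and \eqref{l2}. This changes neither the solutions nor the rank at a solution. Then \eqref{l1} involves only $(\ell,\omega)$.

Given $(\ell,\omega)$, equations \eqref{l2} and \eqref{l3} form a linear system for $(\varpi,\Lambda)$. For $\varepsilon=0$ and $\omega=0$ it reads $\varpi_i=-\Lambda/2$, $\sum t_i\varpi_i=0$, which is invertible. So it remains to solve \eqref{l1}, with surjective differential and with $\omega$ small.

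On a one dimensional block \eqref{l1} is $\ell_i^2=t_i^2$, and there is nothing to prove. On a two dimensional block write $\ell_i=s_iI+v_i\cdot\sigma$, with $v_i\in\mathbb R^3$. Identify the traceless part of $\omega$ with a vector in $\mathbb R^3$. Then \eqref{l1} becomes
\begin{equation}\label{vec}
s_i^2+|v_i|^2=t_i^2,\qquad2s_iv_i-\varepsilon\,\mathsf Jv_i+v_i\times\omega=0,
\end{equation}
where
\[
\mathsf J=\sum_i\big(|v_i|^2-v_iv_i^T\big).
\]

Put $\omega=\varepsilon\omega'$. For the indices with $P_i=\pm t_iI$, the solution $s_i=\pm t_i$, $v_i=0$ is nondegenerate at $\varepsilon=0$. These $v_i$ do not affect $\mathsf J$ to first order.

For the other indices put $s_i=\varepsilon s_i'$ and divide the second equation by $\varepsilon$. At $\varepsilon=0$ we obtain
\begin{equation}\label{top}
|v_i|^2=t_i^2,\qquad(2s_i'-\mathsf J)v_i+v_i\times\omega'=0.
\end{equation}
Let $I_e$ be the set of $i$ with $P_i=\pm t_i\sigma_e$. For $i\in I_e$ take $v_i$ to be $\pm t_i$ times the $e$-th basis vector. Then $\mathsf J$ is diagonal, with entries $\mathsf J_e=W_1+W_2+W_3-W_e$. So \eqref{top} holds with $2s_i'=\mathsf J_e$ and $\omega'=0$.

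We check that the differential of \eqref{top} is onto. The variations of $|v_i|$ and $s_i'$ control the first equations and the components of the second equations along $v_i$. They do not affect the remaining components, which decouple over the three coordinate planes.

In the plane $(e,e')$, tilt $v_i$ towards the axis $e'$ by an angle $\alpha_i$ if $i\in I_e$, and towards the axis $e$ if $i\in I_{e'}$. Put
\[
D=W_{e'}-W_e\ne0,\qquad\Theta=\sum_{i\in I_e\cup I_{e'}}t_i^2\alpha_i.
\]
Then $-\Theta$ is the variation of $\mathsf J_{ee'}$. Let $o$ be the component of $\omega'$ normal to the plane, with a suitable sign. The linearized equations, with arbitrary right hand sides $f_i$, are
\[
D\alpha_i+\Theta+o=f_i\quad(i\in I_e),\qquad-D\alpha_i+\Theta-o=f_i\quad(i\in I_{e'}).
\]
Solve these for the $\alpha_i$, treating $\Theta$ and $o$ as given. The result is consistent with the definition of $\Theta$ exactly when
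\[
(W_e+W_{e'})\,o=\sum_{I_e}t_i^2f_i-\sum_{I_{e'}}t_i^2f_i.
\]
This can be solved for $o$, so the differential is onto. The implicit function theorem now solves \eqref{vec} for small $\varepsilon$, and the proposition is proved.
\end{proof}

\section{Topology at infinity}\label{topology}

In this section we encode a simplicial complex by elementary forms and prove the main theorems. We use a standard fact \cite{Du}. If $\alpha\ge0$ is a continuous semialgebraic function on a compact semialgebraic set, then the inclusion $\{\alpha=0\}\subset\{\alpha\le s\}$ is a homotopy equivalence for all small $s>0$.

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
\emph{The equations.} After a barycentric subdivision, $K$ is a flag complex. It is then the set of tuples $(\xi_v)$, indexed by the vertices, such that $\xi_v\ge0$, $\sum\xi_v=1$, and $\xi_v\xi_{v'}=0$ whenever $\{v,v'\}$ is a non-edge, that is, a pair of distinct vertices not joined by an edge.

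Take one block $x_0\in\C$. For each $a$ which is a vertex or a non-edge, take two more blocks $x_a\in\C^2$ and $z_a\in\C$. Impose first
\[
|x_a|^2=|z_a|^2,\qquad\sigma_2(x_a)=0,\qquad|z_a|^2+\sigma_3(x_a)=2|x_0|^2.
\]
When $|x_0|=1$, these say that $x_a$ is a unit complex multiple of $(1,\xi_a)$, where $\xi_a=\frac12\sigma_1(x_a)$ is real, and that $|z_a|^2=1+\xi_a^2$. Impose next
\[
\sigma_1(x_v)\ge0,\qquad\sum_v\sigma_1(x_v)=2|x_0|^2,
\]
and, for each non-edge $a=\{v,v'\}$,
\[
\sigma_1(x_a)=\sigma_1(x_v)+\sigma_1(x_{v'}),\qquad|z_a|^2+|x_0|^2=|z_v|^2+|z_{v'}|^2.
\]
The last two equations say that $\xi_a=\xi_v+\xi_{v'}$ and $\xi_v\xi_{v'}=0$. Finally impose
\[
P_*(x):=C|x_0|^2-\sum_a(|x_a|^2+|z_a|^2)\ge0,
\]
with $C$ so large that the inequality is strict on the solutions with $|x_0|=1$.

Write each equation as two inequalities. We obtain a system $P_i\ge0$, whose solution set in $\{|x_0|=1\}$ is $T_0$-equivariantly homeomorphic to $K\times T_0$. Each block of each $P_i$ is a real multiple of $I$ or of one Pauli matrix. All three Pauli matrices occur on each two dimensional block.

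\emph{General position.} Replace $P_i$ by $P_i+s\delta_i|x_0|^2$, with $\delta_i>0$. By the theorems of Sard and Fubini, for almost all $(\delta_i)$ and almost all $s$, these inequalities are transverse on $\{|x_0|=1\}$. Because of $P_*$, we have $x_0\ne0$ on $\mathcal P\setminus\{0\}$. So (A2) holds for $\lambda=0$.

Apply the fact quoted above to $\alpha=\max_i(-P_i/\delta_i)_+$, using the original forms. For small $s$ we obtain a $T_0$-equivariant map
\begin{equation}\label{equiv}
K\times T_0\longrightarrow\mathcal P\cap\{|x|=1\}
\end{equation}
which is a homotopy equivalence. Also, no block of $x$ vanishes on $\mathcal P\setminus\{0\}$. By transversality, a small change of the forms changes $\mathcal P\cap\{|x|=1\}$ by an equivariant isotopy. So these properties persist under such changes.

Replace every zero block of every $P_i$ by a small negative multiple of $I$. The forms are now elementary. By inspection, each of them has a block which is a negative multiple of $I$. Hence $|P_i|(x)>P_i(x)$ on $\mathcal P\setminus\{0\}$.

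Next multiply the $P_i$ by generic numbers close to one. This leaves $\mathcal P$ unchanged. By Sard's theorem it gives (A2) for $\lambda=\pm1$, and it makes $W_1,W_2,W_3$ distinct on each block.

Finally, add $b+1$ or $b+2$ copies of the elementary form $P_*+s'|x|^2$, with $s'>0$ small and $P_*$ in its present form. These exceed $P_*$ for $x\ne0$, so they never take part in (A2). The choice between $b+1$ and $b+2$ lets us prescribe the parity of $r$. Now $(P_i,|P_i|)$ satisfies (A1) and (A2).

\emph{The weights.} Let $q_i$ be the integer part of $R|P_i|$, except that for $b$ of the added copies we increase the weight by one on one block, a different block for each copy. The differences between the copies show that the weights generate $\mathbb Z^b$. Hence the homomorphism $T\to T_0$ is onto, and its kernel $T'$ is a torus of dimension $c=r-b$.

By Proposition \ref{solve} and the openness of (A1) and (A2), we obtain an admissible $(q,d,B)$ for which \eqref{equiv} is still available.

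Let $n\equiv r\pmod 2$ be large. Choose integers $N_j$ with $n=2k+2\sum N_j-3r$, asymptotically proportional to the $d_j$. Put $4\eta=\sum d_j/\sum(N_j-1)$. Then Theorem \ref{E} provides the solitons on $M_1$ and $M'=M_{-1}$.

\emph{The homotopy types.} Let $N=\min N_j$. Let $Z$ be one of $Z_1$, $Z_{-1}$ and $Z_0\cap\{|x|=1\}$, and let $\mathcal Q\subset\C^k$ be its image under $(x,y)\mapsto x$. By (A2), $\mathcal Q$ is a manifold with corners.

The sets $\{y_i=0\}$ are submanifolds of $Z$ of codimension at least $2N$. Their complement is the product of the interior of $\mathcal Q$ with the spheres $S^{2N_j-1}$. So $Z\to\mathcal Q$ is $(2N-1)$-connected. Since $T$ acts freely on $Z$, we obtain, up to homotopy, a $(2N-1)$-connected map
\[
Z/T\longrightarrow\mathcal Q\times_TET.
\]

For $Z_1$, the set $\mathcal Q$ is star shaped. The target is then homotopy equivalent to $BT$, so $M_1$ is simply connected.

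For the link, $\mathcal Q=\mathcal P\cap\{|x|=1\}$. By \eqref{equiv}, the target is homotopy equivalent to
\[
K\times(T_0\times_TET)\simeq K\times BT'=K\times(\C P^\infty)^c.
\]

For $Z_{-1}$, the map $x\mapsto(x/|x|,\min_iB_i(x))$ identifies $\mathcal Q$ equivariantly with the product of $[1,\infty)$ and the interior of $\mathcal P\cap\{|x|=1\}$. So the target is again homotopy equivalent to $K\times(\C P^\infty)^c$.

Since $2N-1\ge m$ for large $n$, and both parities of $n$ are covered, the theorems are proved.
\end{proof}

\end{document}
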